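\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\kk}{\Bbbk}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Iarrobino's algebras of length $78$ form a component of the punctual Hilbert scheme of $\A^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the compressed algebras with Hilbert function $(1,3,6,10,15,21,17,5)$ fill an irreducible component of the punctual Hilbert scheme of $\A^3$. Hence either they form a component of the full Hilbert scheme, or Iarrobino's bound $78$ for reducibility is not sharp. The proof degenerates $\A^3$ to the product of a quadric cone and a line.
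\end{abstract}

\section{Introduction}\label{sec:intro}

Let $H^d$ be the Hilbert scheme of $d$ points in $\A^3$. Let $H^d_0\subset H^d$ be the \emph{punctual} Hilbert scheme, which parametrizes subschemes supported at the origin. Each has an evident irreducible component: the smoothable component of $H^d$, of dimension $3d$, and the curvilinear component of $H_0^d$, of dimension $2d-2$. For the plane there are no others \cite{Fog,Bri}. For $\A^3$ there are, and we are concerned with the following question.
\begin{center}
\emph{What are the other components, and when do they first appear?}
\end{center}

Douvropoulos, Jelisiejew, N{\o}dland and Teitler \cite{DJNT} proved that $H^d$ is irreducible for $d\le 11$, and Jelisiejew and Keneshlou \cite{JK} did the same for $H^d_0$. In the other direction, Iarrobino showed that $H^d$ is reducible for large $d$ \cite{Iar72}, and then for all $d\ge 78$ \cite[Example~4.3]{Iar84}. This bound has not been improved. It comes from an irreducible locus $L\subset H^{78}_0$, the closure of a family of compressed algebras with Hilbert function
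\[
 (1,3,6,10,15,21,17,5).
\]
The locus $L$ has dimension $232$, so its translates form a locus $\cL\subset H^{78}$ of dimension $235>3\cdot 78$.

Such a count proves that another component exists, but it does not identify one. Giovenzana, Giovenzana, Graffeo and Lella \cite{GGGL} and \v{S}ivic \cite{Siv} have found many more large loci, with the same limitation. The 2026 version of Jelisiejew's problem list \cite{JelOpen} records that no further component of $H^d$ or of $H^d_0$ has been described, for any $d$, and asks whether $\cL$ is one. Our main result answers the punctual form of this question.

\begin{theorem}\label{thm:main}
Iarrobino's locus $L$ is an irreducible component of $H^{78}_0$.
\end{theorem}

Thus a general algebra of Iarrobino's type is not a limit of local algebras of any other type. For the full Hilbert scheme we obtain an alternative.

\begin{corollary}\label{cor:main}
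At least one of the following holds.
\begin{enumerate}
\item The locus $\cL$ is an irreducible component of $H^{78}$.
\item For some $d\le 77$ we have $\dim H^d>3d$, so that $H^d$ is reducible.
\end{enumerate}
\end{corollary}

So if $78$ is the first length at which $H^d$ is reducible, then $\cL$ is a non-smoothable component at that length. We do not exclude the second case, and we do not determine the first reducible $H^d$. We prove Theorem~\ref{thm:main} and Corollary~\ref{cor:main} in Section~\ref{sec:proof}, after recalling background in Section~\ref{sec:prereq} and developing the tools in Section~\ref{sec:methods}.

In Section~\ref{sec:order6} we turn to a question raised at the end of \cite{DJNT}, namely whether Iarrobino's method can work below $78$. Let $\mm$ be the ideal of the origin. We bound all families of ideals which, like Iarrobino's, have no equation of order less than six.

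\begin{proposition}\label{prop:order6}
For $56\le d\le 78$, the ideals in $H^d_0$ that are contained in $\mm^6$ form a set of dimension at most $4d-80$. Equality holds when $d$ is even and $d\ge 68$.
\end{proposition}

For $d\le 77$ the translates of this set have dimension at most $4d-77\le 3d$. So these ideals cannot produce the second case of Corollary~\ref{cor:main}.

Here is the idea of the proofs. The standard ways to recognize a component use a small tangent space \cite{IE,JelElem}, and the tangent spaces of $H^d$ are too large for them; see \cite{Siv}. We bound dimensions directly instead. For a quadratic form $Q(x,y,z)$, the hypersurface $Q=tw$ in $\A^4$ is isomorphic to $\A^3$ when $t\ne0$. When $t=0$ it is $\Sigma\times\A^1$, where $\Sigma$ is the cone $Q=0$. A finite subscheme of $\Sigma\times\A^1$ amounts to a module on $\Sigma$, an endomorphism $w$ of that module, and a cyclic vector. A theorem of Lusztig \cite{Lus} bounds the number of parameters for the module, and the rest is linear algebra.

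We use this twice. A quadric of rank three shows that a family strictly containing $L$ would consist of ideals with several equations of order at most four. A quadric of rank two then shows that such a family has dimension at most $228$, which is absurd. No computer calculation is needed.

The ingredients have a history. For $Q$ of rank three, our family is the cone over the classical degeneration of $\PP^2$ to $\PP(1,1,4)$; see \cite{Man}. Quivers were applied to Hilbert schemes of Kleinian singularities in \cite{CGGS}. Counting commuting matrices through their centralizers is a standard device; see \cite{Gur,JS}.

Throughout, $\kk$ is an algebraically closed field of characteristic zero.

\section{Prerequisites}\label{sec:prereq}

\paragraph{Punctual Hilbert schemes.}
For a closed subscheme $X\subset\A^n$ through the origin, let $H^d_0(X)$ be the set of its subschemes of length $d$ supported at the origin. It is a projective algebraic set, and we identify its points with ideals. We only discuss dimensions and irreducible components, so the scheme structure plays no role.

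A point of $H_0^d(X)$ together with a basis of the quotient algebra is the same as a tuple of commuting nilpotent $d\times d$ matrices that satisfy the equations of $X$, together with a cyclic vector. These data form a principal $\GL_d$-bundle over $H^d_0(X)$; see \cite[Proposition~3.7]{JS}. We call it the \emph{frame bundle}.

\paragraph{Hilbert functions and stable ideals.}
Let $S=\kk[x,y,z]$ and $\mm=(x,y,z)$. The Hilbert function of $I\in H_0^d$ is given by $h_i=\dim (I+\mm^i)/(I+\mm^{i+1})$. We write $h_{\ge i}=\sum_{j\ge i}h_j$. The numbers $\dim S/(I+\mm^i)$ are upper semicontinuous in $I$. Hence the Hilbert function is constant on a dense open subset of any irreducible $Y\subset H^d_0$. We call it the \emph{general Hilbert function} of $Y$.

A monomial ideal $B\subset S$ is \emph{strongly stable} if each of its monomials stays in $B$ when a factor $y$ is replaced by $x$, or a factor $x$ is replaced by $z$. Note the order of the variables. We will use the following property. Let $f$ and $g$ be monomials and let $s\ge0$. Then
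\begin{equation}\label{eq:stable}
 fg\in B,\quad \deg g\le 2s,\quad \deg_z g\le s
 \qquad\Longrightarrow\qquad f\cdot(xz)^s\in B .
\end{equation}
To see this, multiply $g$ by a power of $y$ to reach degree $2s$, replace every $y$ in it by $x$, and then replace $s-\deg_z g$ factors $x$ by $z$.

\begin{lemma}\label{lem:borel}
Let $Y\subset H^d_0$ be closed, irreducible and $\GL_3$-invariant, with general Hilbert function $h$. Then $Y$ contains a strongly stable ideal with Hilbert function $h$.
\end{lemma}

\begin{proof}
The ideal of lowest degree forms of $I$ is a limit of rescalings of $I$. So $Y$ contains homogeneous ideals with Hilbert function $h$. They form a projective $\GL_3$-invariant set, which has a Borel-fixed point. In characteristic zero, Borel-fixed ideals are strongly stable \cite[Theorem~15.23]{Eis}.
\end{proof}

\paragraph{Iarrobino's locus.}
Linear forms act on the dual spaces $S_i^*$ by contraction. Choose
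\begin{enumerate}
\item a $5$-dimensional subspace $V\subset S_7^*$ such that $S_1V\subset S_6^*$ has dimension $15$;
\item an $11$-dimensional subspace $U$ of the $13$-dimensional space $(S_1V)^\perp\subset S_6$;
\item a linear map $\tau\colon U\to S_7/V^\perp$.
\end{enumerate}
Since $S_1U\subset V^\perp$, the space
\begin{equation}\label{eq:ideal}
 I=\{f_6+f_7 : f_6\in U,\ f_7\in S_7,\ f_7+V^\perp=\tau(f_6)\}\oplus S_{\ge 8}
\end{equation}
is an ideal. It has Hilbert function $(1,3,6,10,15,21,17,5)$, and it determines $(V,U,\tau)$. These ideals form an irreducible family of dimension
\[
 5\cdot31+11\cdot2+11\cdot5=232 .
\]
Its closure is the locus $L$. The inverse system of a general member is generated by five general polynomials of degree seven and two of degree six.

\section{Degenerating 3-space}\label{sec:methods}

Let $Q$ be one of the quadrics $xz-y^2$ and $xz$, and put $O=S/(Q)$.

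\subsection{Modules on a quadric cone}

Let $\cN_d$ be the set of triples $(x,y,z)$ of commuting nilpotent $d\times d$ matrices with $Q(x,y,z)=0$. Its points are the $O$-module structures on $\kk^d$ that are supported at the origin.

We need Lusztig's theorem for the cyclic quiver. Let $N\ge2$, and grade $\kk[u,v]$ by $\ZZ/N$, with $\deg u=1$ and $\deg v=-1$. For $\mathbf d=(d_i)_{i\in\ZZ/N}$, let $\Lambda_{\mathbf d}$ be the variety of graded $\kk[u,v]$-module structures on $\bigoplus_i\kk^{d_i}$ in which $u$ and $v$ are nilpotent. Then \cite[Theorem~12.3]{Lus} gives
\begin{equation}\label{eq:lusztig}
 \dim\Lambda_{\mathbf d}=\sum_{i\in\ZZ/N}d_id_{i+1}.
\end{equation}

\begin{lemma}\label{lem:modules}
For both choices of $Q$ we have $\dim\cN_d\le d^2$.
\end{lemma}

\begin{proof}
Take $N=2$ if $Q=xz-y^2$, and $N=d+1$ if $Q=xz$. Since $y^d=0$, in both cases every $M\in\cN_d$ is a module over
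\[
 O'=S/(xz-y^N)\cong\kk[u^N,uv,v^N],
\]
the degree zero part of $\kk[u,v]$. The module $\kk[u,v]\otimes_{O'}M$ is graded and nilpotent, and its length is bounded in terms of $d$. It is generated by its degree zero part, which is $M$.

For $\mathbf d$ with $d_0=d$, let $\Lambda^\circ_{\mathbf d}\subset\Lambda_{\mathbf d}$ be the open set of modules generated in degree zero. Taking the degree zero part is a morphism from $\Lambda^\circ_{\mathbf d}$ to the space of triples of $d\times d$ matrices. We have just seen that finitely many of the images cover $\cN_d$. The group $\prod_{i\ne0}\GL_{d_i}$ acts freely on $\Lambda_{\mathbf d}^\circ$ and preserves the fibers of this morphism. By \eqref{eq:lusztig}, each image has dimension at most
\[
 \sum_i d_id_{i+1}-\sum_{i\ne0}d_i^2
 =d^2-\frac12\sum_i(d_i-d_{i+1})^2\le d^2. \qedhere
\]
\end{proof}

\subsection{Limits of families}

For $t\in\kk$ let
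\[
 R_t=\kk[x,y,z,w]/(Q-tw),\qquad X_t=\Spec R_t .
\]
We grade $R_t$ by $\deg x=\deg y=\deg z=1$ and $\deg w=2$. The monomials not divisible by $xz$ form a basis of $R_t$ for every $t$, so the graded pieces $(R_t)_i$ form vector bundles over the $t$-line. For $t\ne0$ the natural map $S\to R_t$ is an isomorphism of graded rings. For $t=0$ we have $R_0=O[w]$.

The sets $H^d_0(X_t)$ are the fibers of a closed subset of $H^d_0(\A^4)\times\A^1$. Over $t\ne0$ we identify this subset with $H^d_0\times(\A^1\setminus0)$. For a closed irreducible $Y\subset H^d_0$, let $\cY$ be the closure of $Y\times(\A^1\setminus0)$, and let
\[
 \lim Y\subset H^d_0(X_0)
\]
be the fiber of $\cY$ over $t=0$.

\begin{lemma}\label{lem:limit}
Every irreducible component of $\lim Y$ has dimension $\dim Y$. If $h$ is the general Hilbert function of $Y$, then every $J\in\lim Y$ satisfies
\[
 h_0+\dots+h_{i-1}\le\dim R_0/\bigl(J+(R_0)_{\ge i}\bigr)\qquad\text{for all } i .
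\]
\end{lemma}

\begin{proof}
The variety $\cY$ is irreducible of dimension $\dim Y+1$, and $\lim Y$ is the zero set of the nonzero function $t$. This gives the first claim. The function $\dim R_t/(J+(R_t)_{\ge i})$ is upper semicontinuous on $\cY$, and its general value is $h_0+\dots+h_{i-1}$. This gives the second.
\end{proof}

\begin{lemma}\label{lem:local}
Let $J\in H^d_0(X_0)$ and $e=\dim\End_O(R_0/J)$. Then every irreducible closed subset of $H^d_0(X_0)$ containing $J$ has dimension at most $d+e-1$.
\end{lemma}

\begin{proof}
The ideals $J'$ with $\dim\End_O(R_0/J')\le e$ form an open neighborhood $\Omega$ of $J$. The frame bundle over $\Omega$ has dimension $\dim\Omega+d^2$. Map it to $\cN_d$ by forgetting $w$ and the cyclic vector. In the fiber over a module $M$, the matrix $w$ is a nilpotent element of $\End_O(M)$. The identity is not nilpotent, so the fiber has dimension at most $(e-1)+d$. Now apply Lemma~\ref{lem:modules}.
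\end{proof}

\subsection{A bound in terms of the Hilbert function}

On $\A^3$ the function $w=Q/t$ vanishes to order two. The next result refines the count above by carrying this fact to the limit.

\begin{proposition}\label{prop:bound}
Let $Y\subset H^d_0$ be closed and irreducible, with general Hilbert function $h$. Suppose that $Y$ contains a strongly stable ideal $B$ with Hilbert function $h$, and let $n$ be the least integer with $(xz)^n\in B$. Assume that $n\le2$, or that $n=3$ and $z^5\notin B$. Then
\[
 \dim Y\le \sum_{j=0}^n h_{\ge 2j}.
\]
\end{proposition}

\begin{proof}
We take $Q=xz$. The basis monomials of $R_t$ are the products $gw^j$, where $g$ is a monomial of $S$ not divisible by $xz$. For $t\ne0$, the ideal $B\subset R_t$ is spanned by those $gw^j$ for which $g(xz)^j\in B$. This set does not depend on $t$, so it also spans an ideal $J_0\in\lim Y$. Let $\mathcal B$ be the set of the other $d$ basis monomials. As an $O$-module,
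\[
 M_0:=R_0/J_0=\bigoplus_{j=0}^{n-1}(O/B_j)\,w^j ,
\]
where $B_j\subset O$ is spanned by the monomials $g$ with $g(xz)^j\in B$.

\emph{Step 1: the $O$-module $M_0$ has no nonzero endomorphism of negative degree.}
Suppose that it has one. Since the $B_j$ are monomial ideals, there are then indices $i<j<n$ and a monomial $g\in O$ with
\[
 gB_j\subset B_i,\qquad \deg g\le 2s-1,\quad\text{where } s=j-i .
\]
Let $y^a$ be the least power of $y$ in $B_j$. We have $a\ge1$ because $j<n$. From $gy^a\in B_i$ we get $y^{a-1}(xz)^i\cdot gy\in B$. If $\deg_zg\le s$, then \eqref{eq:stable} gives $y^{a-1}(xz)^j\in B$, against the choice of $a$. Therefore $s+1\le\deg_zg\le2s-1$. This forces $n=3$, $(i,j)=(0,2)$ and $g=z^3$. Now $x^3z^3\in B$ implies $x^2z^4\in B$, that is, $z^2\in B_2$. Hence $z^5=gz^2\in B$, contrary to our assumption.

\emph{Step 2: filtrations on nearby modules.}
Let $\cY^\circ\subset\cY$ be the open neighborhood of $J_0$ on which $\mathcal B$ is a basis of the quotient algebra $M$. At each point of $\cY^\circ$, let $F^i\subset M$ be the span of the elements of $\mathcal B$ of degree at least $i$. It has dimension $h_{\ge i}$.

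At a general point of $\cY^\circ$ we have $t\ne0$ and the Hilbert function is $h$. There $F^i$ is contained in $\mm^iM$ and has the same dimension, so the two are equal. Thus
\begin{equation}\label{eq:filtration}
 xF^i+yF^i+zF^i\subset F^{i+1},\qquad wF^i\subset F^{i+2}.
\end{equation}
These conditions are closed, so they hold on all of $\cY^\circ$.

For $J\in\cY^\circ\cap\lim Y$ we therefore have a graded $O$-module $\gr_FM$ with basis $\mathcal B$. Its structure constants are regular functions of $J$, and at $J_0$ it equals $M_0$. Hence there is an open neighborhood $\Omega$ of $J_0$ in $\lim Y$ on which
\begin{enumerate}
\item[(a)] $\gr_FM$ is generated by $n$ elements, of degrees $0,2,\dots,2n-2$;
\item[(b)] $\gr_FM$ has no nonzero endomorphism of negative degree.
\end{enumerate}
By Lemma~\ref{lem:limit}, we have $\dim\Omega=\dim Y$.

\emph{Step 3: a fixed module has only finitely many such filtrations.}
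Fix $M\in\cN_d$. The flags $F$ in $M$ that have $\dim F^i=h_{\ge i}$ and satisfy the first condition in \eqref{eq:filtration} form a closed subscheme of a flag variety. A tangent vector to it at $F$ has the form $(1+\varepsilon\delta)F$. Here $\delta\in\End_\kk(M)$, and the commutators of $\delta$ with $x$, $y$ and $z$ send each $F^i$ into $F^{i+1}$.

Suppose that the tangent vector is nonzero. Then the largest $s$ such that $\delta F^i\subset F^{i+s}$ for all $i$ is negative. The map of degree $s$ that $\delta$ induces on $\gr_FM$ is nonzero, and it commutes with $x$, $y$ and $z$ because $s+1<1$. So (b) fails. Hence the flags satisfying (b) are isolated points of the subscheme, and there are finitely many of them.

\emph{Step 4: the count.}
Map the frame bundle over $\Omega$ to $\cN_d$, and consider the fiber over $M$. Each point of the fiber gives a flag $F$ in $M$ satisfying (a) and (b). By Step 3, finitely many flags occur. For each of them, (a) shows that $M$ is generated by elements $e_j\in F^{2j}$ with $0\le j<n$. The endomorphism $w$ is determined by the elements $we_j\in F^{2j+2}$, and the cyclic vector depends on at most $d=h_{\ge0}$ parameters. So the fiber has dimension at most $\sum_{j=0}^nh_{\ge2j}$. The frame bundle has dimension $\dim Y+d^2$, and Lemma~\ref{lem:modules} finishes the proof.
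\end{proof}

\begin{corollary}\label{cor:loworder}
Let $Y$ be an irreducible component of $H^{78}_0$ whose general Hilbert function satisfies $h_0+\dots+h_4\le30$. Then $\dim Y\le228$.
\end{corollary}

\begin{proof}
The group $\GL_3$ is connected, so it preserves $Y$. Let $B\in Y$ be given by Lemma~\ref{lem:borel}. There are $31$ monomials of degree at most $4$ that are not divisible by $z^3$, so one of them lies in $B$. By \eqref{eq:stable}, we have $(xz)^2\in B$. Proposition~\ref{prop:bound} now gives
\[
 \dim Y\le 78+h_{\ge2}+h_{\ge4}\le78+76+74=228. \qedhere
\]
\end{proof}

\section{Proof of main theorem}\label{sec:proof}

In this section $Q=xz-y^2$. Then $O=\kk[u^2,uv,v^2]$ is a domain, and $O_i$ is the space of binary forms of degree $2i$. Let
\[
 E=O\oplus Ow\oplus Ow^2\subset R_0 .
\]
The dimensions of $E_0,\dots,E_7$ are $1,3,6,10,15,21,27,33$. We first find a point of $\lim L$ whose module has few endomorphisms, and then apply Lemma~\ref{lem:local} at that point.

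\subsection{A limit with few endomorphisms}

\begin{lemma}\label{lem:V}
A general $5$-dimensional subspace $V\subset E_7^*$ has the following properties.
\begin{enumerate}
\item[(a)] The contraction map $O_1\otimes V\to(O_6\oplus O_4w)^*$ is injective.
\item[(b)] The contraction map $O_1\otimes V\to O_6^*$ is surjective.
\item[(c)] For every nonzero $p\in E_3$, the image of $O_4\,p$ in $E_7/V^\perp$ has dimension at least $4$.
\item[(d)] For every nonzero $q\in E_5$, the space $O_2\,q$ is not contained in $V^\perp$.
\end{enumerate}
\end{lemma}

\begin{proof}
Conditions (a) and (b) are open, so one example of each is enough. We use the basis dual to the monomial basis of $E$. Let $\lambda_a$ be the dual of $u^av^{14-a}\in O_7$. Then $O_1\lambda_a$ is spanned by the duals of the monomials $u^bv^{12-b}$ with $a-2\le b\le a$ and $0\le b\le12$. So (b) holds for the span of $\lambda_2,\lambda_5,\lambda_8,\lambda_{11},\lambda_{14}$. Condition (a) holds when $\lambda_{14}$ is replaced by the dual of $u^2v^8w$.

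For a fixed $p\ne0$, the space $O_4\,p$ has dimension $9$. The spaces $V$ that pair with it with rank at most $3$ have codimension $(5-3)(9-3)=12$ in the Grassmannian. Since $\dim\PP(E_3)=9$, this proves (c).

For a fixed $q\ne0$, the space $O_2\,q$ has dimension $5$. The spaces $V$ that annihilate it have codimension $25$. Since $\dim\PP(E_5)=20$, this proves (d).
\end{proof}

Fix such a $V$. Let $W=(O_1V)^\perp\subset E_6$, which has dimension $27-15=12$ by (a). We write the elements of $E_6$ as $f=f_0+f_1w+f_2w^2$, with $f_j\in O_{6-2j}$.

\begin{lemma}\label{lem:U}
There is a $10$-dimensional subspace $U'\subset W$ with the following properties.
\begin{enumerate}
\item[(i)] The map $U'\to O_2$, $f\mapsto f_2$, is surjective.
\item[(ii)] If $p\in E_3$ and $q\in E_5$ satisfy $f_1p+f_2q\in V^\perp$ for all $f\in U'$, then $p=0$ and $q=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W_1=\{f\in W: f_2=0\}$. By (a), it has dimension $22-15=7$. Hence $f\mapsto f_2$ maps $W$ onto the $5$-dimensional space $O_2$. By (b), we have $W\cap O_6=0$. So $f\mapsto f_1$ embeds $W_1$ in $O_4$ as a subspace of codimension $2$.

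For a nonzero $p\in E_3$, consider the map
\[
 W_1\to E_7/V^\perp,\qquad f\mapsto f_1p .
\]
By (c), its rank is at least $2$. Its kernel therefore has dimension at most $5$, and contains at most one $5$-dimensional subspace. As $p$ runs over $\PP(E_3)=\PP^9$, these subspaces form a set of dimension at most $9$ in $\Gr(5,W_1)$, which has dimension $10$. Choose $U_1\in\Gr(5,W_1)$ outside this set, and let $U'$ be the sum of $U_1$ and a complement of $W_1$ in $W$.

Property (i) is clear. In (ii), taking $f\in U_1$ gives $p=0$. Then $O_2\,q\subset V^\perp$ by (i), and so $q=0$ by (d).
\end{proof}

Fix such a $U'$, and set
\[
 K=U'\oplus V^\perp\oplus E_{\ge8}\subset E,\qquad J=K\oplus w^3R_0\subset R_0 .
\]
Then $J$ is a homogeneous ideal of $R_0$. The quotient $M=R_0/J=E/K$ has graded pieces of dimensions $1,3,6,10,15,21,17,5$.

\begin{lemma}\label{lem:inlimit}
The ideal $J$ lies in $\lim L$.
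\end{lemma}

\begin{proof}
Repeat the construction \eqref{eq:ideal} with $R_t$ in place of $S$, for all $t$ at once. It yields ideals also for $t=0$, because multiplication by $w$ sends $(R_t)_{\ge6}$ into $(R_t)_{\ge8}$. The pairs $(t,V)$ form an open subset of a Grassmann bundle over $\A^1$. The choice of $U$ gives a Grassmann bundle over that, and the choice of $\tau$ gives a vector bundle. So the space of all $(t,V,U,\tau)$ is irreducible, and its part with $t\ne0$ is dense. It follows that every ideal obtained for $t=0$ lies in $\lim L$.

The ideal $J$ is one of these. Extend our $V$ by zero on the summand $O_1w^3$ of $(R_0)_7$, and take $U=U'\oplus\kk w^3$ and $\tau=0$.
\end{proof}

\begin{lemma}\label{lem:end}
We have $\dim\End_O(M)\le158$.
\end{lemma}

\begin{proof}
An endomorphism is determined by the images of $1$, $w$ and $w^2$. So the endomorphisms of degree at least $2$ span a space of dimension at most
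\[
 \dim M_{\ge2}+\dim M_{\ge4}+\dim M_{\ge6}=74+58+22=154 .
\]
Since $\dim O_{\le1}=4$, it remains to show that every homogeneous endomorphism $\phi$ of degree $s\le1$ is multiplication by an element of $O_s$.

We have $M_s=O_s$, so after subtracting such a multiplication we may assume that $\phi(1)=0$. The modules $M$ and $E$ agree in degrees at most $5$. Put
\[
 p=x^{1-s}\phi(w)\in E_3,\qquad q=x^{1-s}\phi(w^2)\in E_5 .
\]
Every $f\in U'$ is zero in $M$. Applying $x^{1-s}\phi$ to it shows that $f_1p+f_2q\in V^\perp$. By Lemma~\ref{lem:U}, we get $p=0$ and $q=0$. As $E$ is torsion-free, it follows that $\phi=0$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Y$ be an irreducible component of $H^{78}_0$ containing $L$, and suppose that $Y\ne L$. Then $\dim Y\ge233$. By Lemma~\ref{lem:inlimit}, the ideal $J$ lies in $\lim Y$. Let $C$ be an irreducible component of $\lim Y$ containing $J$. By Lemma~\ref{lem:limit}, we have $\dim C\ge233$.

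The additive group $O_1\cong\kk^3$ acts on $R_0=O[w]$ by the substitutions $w\mapsto w+\ell$, and so it acts on $H^{78}_0(X_0)$. Consider the action map
\[
 O_1\times C\to H^{78}_0(X_0).
\]
Its source is irreducible of dimension at least $236$. The closure of its image is irreducible and contains $J$. By Lemmas~\ref{lem:local} and~\ref{lem:end}, this closure has dimension at most $78+158-1=235$. Hence every nonempty fiber has positive dimension. In particular, the fiber over $J$ contains a point other than $(0,J)$. This means that $C$ contains the image $J'$ of $J$ under a substitution $w\mapsto w+\ell$ with $\ell\ne0$.

The ideal $J'$ contains $(w+\ell)^3$, whose lowest degree form is the cubic $\ell^3$. For every $f\in U'$ it also contains
\[
 f_0+f_1(w+\ell)+f_2(w+\ell)^2\equiv f_2\,\ell^2 \pmod{(R_0)_{\ge5}} .
\]
By Lemma~\ref{lem:U}(i), the quartics $f_2\ell^2$ span a space of dimension $5$. Therefore
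\[
 \dim R_0/\bigl(J'+(R_0)_{\ge5}\bigr)\le35-1-5=29 .
\]
By Lemma~\ref{lem:limit}, the general Hilbert function of $Y$ satisfies $h_0+\dots+h_4\le29$. Corollary~\ref{cor:loworder} then gives $\dim Y\le228$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Suppose that $\cL$ is not a component of $H^{78}$. Then it lies in a component $Z$ with $\dim Z\ge236$. Translation identifies the closed set of subschemes supported at a single point with $\A^3\times H^{78}_0$. By Theorem~\ref{thm:main}, the locus $\cL=\A^3\times L$ is a component of this set. So a general member of $Z$ is supported at $m\ge2$ points, with lengths $d_1,\dots,d_m\le77$ that add up to $78$. Hence
\[
 \sum_{i=1}^m\bigl(3+\dim H^{d_i}_0\bigr)\ge\dim Z\ge236>\sum_{i=1}^m3d_i .
\]
For some $i$ we get $\dim H^{d_i}\ge3+\dim H^{d_i}_0>3d_i$.
\end{proof}

\section{Ideals of order at least six}\label{sec:order6}

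Proposition~\ref{prop:bound} applies directly to ideals contained in $\mm^6$, whatever their socle degree.

\begin{proof}[Proof of Proposition~\ref{prop:order6}]
The ideals contained in $\mm^6$ form a closed $\GL_3$-invariant subset of $H^d_0$. Let $Y$ be one of its irreducible components, with general Hilbert function $h$, and let $B\in Y$ be given by Lemma~\ref{lem:borel}. The function $h$ begins with $(1,3,6,10,15,21)$, and neither $z^5$ nor $(xz)^2$ lies in $B$.

If $(xz)^3\in B$, then Proposition~\ref{prop:bound} with $n=3$ gives
\[
 \dim Y\le d+(d-4)+(d-20)+(d-56)=4d-80 .
\]
If $(xz)^3\notin B$, then by \eqref{eq:stable} none of the $22$ sextic monomials with $\deg_z\le3$ lies in $B$. This forces $d=78$ and $h=(1,3,6,10,15,21,22)$. The ideals with this Hilbert function form the Grassmannian $\Gr(6,S_6)$, whose dimension is $132<232$.

For sharpness, let $d=68+2b$ with $0\le b\le5$, and consider the Hilbert function $(1,3,6,10,15,21,12+b,b)$. The ideals with this Hilbert function form a set of dimension at least
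\[
 (12+b)(16-b)+b(4+b)=192+8b=4d-80 .
\]
For $b=0$ this set is the Grassmannian $\Gr(16,S_6)$. For $b\ge1$ the estimate is the case of order six of \cite[Theorem~1.1]{Siv}, which gives the lower bound $h_6u+h_7(36-h_7-2u)$, with $u=28-h_6$, for the Hilbert function $(1,3,6,10,15,21,h_6,h_7)$.
\end{proof}

\begin{remark}[What remains for the full Hilbert scheme]
Our argument does not show that a general member of $L$ cannot be deformed to a subscheme with several points in its support. The reason is that Lemma~\ref{lem:modules} applies only to modules supported at the vertex of the cone.

By the proof of Corollary~\ref{cor:main} and by Proposition~\ref{prop:order6}, the locus $\cL$ can fail to be a component of $H^{78}$ in only one way. For some $d\le77$ there would have to be a component of $H^d_0$ of dimension at least $3d-2$ whose general member lies on a surface of multiplicity at most five. We know of no such family. If there is none, then $\cL$ is a component, and it is generically nonreduced, as observed in \cite{JelOpen}.
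\end{remark}

\end{document}
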